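# Cluster faces with rotational symmetry, and the parking conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Douvropoulos and Josuat-Vergès counted the faces of each parabolic type in the generalized cluster complex. We count the faces of each type fixed by each power of the Fomin–Reading rotation, and prove cyclic sieving for every type. The same method proves the Weak and Intermediate Parking Conjectures for all finite irreducible real reflection groups and all Fuss parameters. We also prove Josuat-Vergès's dihedral sieving conjecture for symmetric groups. The main tools are a convex decomposition of the complexified reflection representation and the Brouwer degree.

## 1. Results

Let $W$ be a finite irreducible real reflection group of rank $n\ge2$ and Coxeter number $h$, acting on $V=V_{\mathbb R}\otimes\mathbb C$. Fix $m\ge1$ and put
$$p=mh+1,\qquad M=mh+2,\qquad \zeta=e^{2\pi i/M},\qquad \eta=2\pi/h.$$

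A *flat* is an intersection of reflecting hyperplanes. Write $\langle Y\rangle$ for the smallest flat containing a point or subspace $Y$. The stabilizer of a point $z$ fixes $\langle z\rangle$ pointwise.

For a subspace $Y$, let $Y^\circ=\{y\in Y:\langle y\rangle=\langle Y\rangle\}$. Let $N_Y$ be the setwise stabilizer of $Y$ modulo its pointwise stabilizer. Let $\chi_Y$ be the characteristic polynomial of the arrangement cut out on $Y$ by the reflecting hyperplanes not containing it. Then
$$\sum_{Y'}\chi_{Y'}(x)=x^{\dim Y},\tag{1}$$
where $Y'$ runs over the distinct intersections of $Y$ with flats.

Let $\Gamma$ be the generalized cluster complex and $\mathcal R$ its rotation. Each face has a *parabolic type*, which is a $W$-orbit of flats. The complex $\mathrm{CPF}$ of cluster parking functions has a $W$-action with quotient $\Gamma$. Section 4 recalls the definitions.

### Previous results

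* The main theorem of [DJ1] says that $\Gamma$ has $(-1)^{\dim X}\chi_X(-p)/|N_X|$ faces of type $X$. A case-free proof followed in [DJ3].
* Eu and Fu [EF] proved cyclic sieving under $\mathcal R$ for faces of given dimension in the infinite families, and checked facets in the exceptional types. Pouillart [P] refined this to parabolic types, type by type, when $N_X$ is a reflection group on $X$. Douvropoulos [D] gave related sieving results for traces rather than fixed points.
* The reduced homology of $\mathrm{CPF}$ is concentrated in degree $n-1$ [DJ2]. Josuat-Vergès [J] lifted the dihedral symmetry of $\Gamma$ to $\mathrm{CPF}$ and conjectured the resulting character. He reports that Pouillart proved the rotation case in types $A$ and $B$. The reflection case was left open even in type $A$.
* The Intermediate Parking Conjecture of [ARR, R1] was known in types $A,B,D,I$ [R1, R2]. Its consequence, the Weak Conjecture, was left open in the exceptional types for general $m$ [R1]. In $E_7$ and $E_8$ it was open even for $m=1$ [J, §5].

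### New results

For a root of unity $\lambda$, let $\mathcal L_\lambda$ be the set of subspaces $X'\cap\ker(w-\lambda)$, with $X'$ a flat and $w\in W$.

For a flat $X$, let $D$ be the module of polynomial vector fields on $X$ tangent to its arrangement. It is free [OT1]. The degrees $b_i$ of a homogeneous basis are the Orlik–Solomon exponents. Let $B=\bigoplus_b B_b=D/\mathbb C[X]_+D$, and define
$$\gamma_X(q)=\frac1{|N_X|}\sum_{w\in N_X}\frac{\prod_b\det(1-q^{p+b}w\mid B_b)}{\det(1-qw\mid X^*)}.$$

**Theorem A.** Let $X$ be any flat, $j\in\mathbb Z$, and $\lambda=\zeta^j$.

1. The number of faces of type $X$ fixed by $\mathcal R^j$ is
$$\sum_Y\frac{(-1)^{\dim Y}\chi_Y(-mh-1)}{|N_Y|},$$
summed over the $W$-orbits of $Y\in\mathcal L_\lambda$ with $\langle Y\rangle$ conjugate to $X$.
2. This number equals $\gamma_X(\lambda)$, and $\gamma_X\in\mathbb N[q]$. If $N_X$ is a reflection group on $X$ with degrees $d_i$, then $\gamma_X(q)=\prod_i[p+b_i]_q/[d_i]_q$.
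3. Let $\mathbf R$ be the lift of $\mathcal R$ given in Section 4. The trace of $w\mathbf R^j$ on $\tilde H_{n-1}(\mathrm{CPF})$ is $(-1)^{n-k}p^k$, where $k=\dim\ker(\lambda w-1)$.

The case $j=0$ of part 1 is the main theorem of [DJ1], which we do not assume. Part 3 settles the rotation case of the conjecture in [J] for all $W$.

Let $\mathrm{Park}$ be Rhoades's set of noncrossing parking functions, recalled in Section 6. It carries an action of $W\times\mu_{mh}$, where $\mu_d$ denotes the $d$th roots of unity. This group also acts on $V$, with $\mu_{mh}$ acting by scalars.

An *hsop* will mean a $W$-equivariant homogeneous polynomial map $\Theta:V\to V$ of degree $p$ with $\Theta^{-1}(0)=\{0\}$. By a theorem of Etingof, there is an hsop whose fixed scheme $V^\Theta$ is reduced; see [ARR, §12] and [R2].

**Theorem B.** Every subgroup $G\le W\times\mu_{mh}$ fixes exactly $p^{\dim V^G}$ elements of $\mathrm{Park}$. Hence $\mathrm{Park}\cong V^\Theta$ as $W\times\mu_{mh}$-sets whenever $V^\Theta$ is reduced. In particular, the Weak and Intermediate Conjectures hold.

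**Theorem C** ([J, Conjecture 1.3]). Let $W$ be a symmetric group and $m=1$. As a representation of the product of $W$ with the dihedral group, the top homology of $\mathrm{CPF}$ is isomorphic to the diagonal coinvariants twisted by a sign character of the dihedral group.

Theorems A(1), A(3) and B are proved without the classification. Theorem A(2) uses the freeness theorem [OT1], whose proof is case by case. We do not address whether *every* $V^\Theta$ is reduced, which is the Strong Conjecture.

## 2. A convex decomposition of $V$

The vectors $v_t$ below are rescalings of the Petrie polygon vertices of Brady and Watt [BW]. Encoding points by factorizations of a Coxeter element is inspired by Bessis's description of the Lyashko–Looijenga map [Be], but we use no results about that map.

### Absolute order

Let $T$ be the set of reflections. Let $S_+\sqcup S_-$ be the bipartition of the simple reflections, and $c=c_+c_-$ the bipartite Coxeter element. Let $\ell$ be reflection length, $\le$ the absolute order, and $\mathrm{Mov}(w)=\operatorname{im}(1-w)$.

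All factorizations of elements below $c$ are understood to be length-additive. Trivial factors are allowed. We use the following standard facts (see [BW] and its references):

* $\ell(w)=\dim\mathrm{Mov}(w)$, and $1-c$ is invertible.
* Moved spaces form a direct sum along a factorization.
* Subproducts of a factorization of $c$ are length-additive and lie below $c$.
* Every reflection lies below $c$. On $[1,c]$, the order is inclusion of moved spaces.

For $\pi\le c$, define the flat
$$U(\pi)=\ker(c-\pi)=(1-c)^{-1}\mathrm{Mov}(\pi).$$
Then $U(\pi_1\cdots\pi_r)=\bigoplus U(\pi_j)$, and $U(t)\subseteq U(\pi)$ if and only if $t\le\pi$. If $\pi'\pi''\le c$, then $\pi''\le\pi'^{-1}c$. Therefore
$$\pi''\text{ acts as }1\text{ on }U(\pi')\text{ and as }c\text{ on }U(\pi'').\tag{2}$$

Put $T_0=S_-$, $T_1=S_+$ and $T_{k+2}=cT_kc^{-1}$. By Steinberg [S], $T_{k+h}=T_k$ and $T=T_1\sqcup\dots\sqcup T_h$. Let $\Pi\subset\mathbb C$ be the convex hull of $\mu_h$.

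**Lemma 1.** There are a linear form $Z$ on $V$ with $Z\circ c=e^{-i\eta}Z$, and vectors $v_t\in U(t)$ with $Z(v_t)=1$, such that:

* $Z(Wv_t)\subseteq\Pi$, and the only points of $Wv_t$ sent to $\partial\Pi$ are the $c^kv_t$;
* $\bar v_t=e^{i(1-k)\eta}v_t$ for $t\in T_k$.

*Proof.* Let $\omega_s$ be the fundamental weights. By [S], the Coxeter plane is spanned by two vectors $x_\pm$ at angle $\eta/2$, where $x_\pm$ is a strictly positive combination of the $\omega_s$ with $s\in S_\pm$. On this plane, $c_\mp$ is the reflection fixing $x_\pm$.

Identify the plane with $\mathbb C$ so that $x_+$ and $x_-$ have arguments $0$ and $-\eta/2$. Let $Z$ be the orthogonal projection onto it, extended $\mathbb C$-linearly. Then $Z\circ c=e^{-i\eta}Z$. For $s\in S_\pm$, the weight $\omega_s$ is fixed by $c_\mp$ and satisfies $(\omega_s,x_\pm)>0$. So it projects to a positive multiple of $x_\pm$.

The line $U(s)$ is spanned by $\nu=\omega_s$ if $s\in S_+$, and by $\nu=c^{-1}\omega_s$ if $s\in S_-$. Put $v_s=\nu/Z(\nu)$. The formula for $\bar v_s$ follows.

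In both cases $\{\nu,c\nu\}=\{\omega_s,s\omega_s\}$. This is the orbit of $\omega_s$ under the stabilizer of the dominant vector $x_\mp$. It is therefore exactly the set where $(x_\mp,\cdot)$ is maximal on $W\omega_s$. This proves the first assertion along one edge of $\Pi$, and applying powers of $c$ proves it along all edges.

Finally, conjugation by powers of $c$ gives the result for all $t$, with $cv_t=e^{-i\eta}v_{ctc^{-1}}$. ∎

### The cones $C(\pi)$

Let $C(\pi)$ be the real cone generated by the $v_t$ with $t\le\pi$. A *splitting* $\pi=\pi'\pi''$ decomposes each $y\in U(\pi)$ as $y'+y''$. Call $\operatorname{Im}Z(y')$ the *slack* of $y$ at this splitting. A splitting is *proper* if both factors are nontrivial.

**Lemma 2.** For $t\le\pi$, the slack of $v_t$ is nonnegative. It vanishes exactly when $t\le\pi'$ or $t\le\pi''$.

*Proof.* By (2), $\pi''v_t=v_t'+cv_t''$. Since $Z(v_t')+Z(v_t'')=1$,
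$$\operatorname{Re}\big(e^{i\eta/2}Z(\pi''v_t)\big)=\cos(\eta/2)-2\sin(\eta/2)\operatorname{Im}Z(v_t').$$
By Lemma 1 the left side is at most $\cos(\eta/2)$. Equality holds exactly when $\pi''v_t\in\{v_t,cv_t\}$, that is, when $v_t''=0$ or $v_t'=0$. ∎

**Lemma 3.** A vector $y\in U(\pi)$ lies in $C(\pi)$ if it satisfies the following conditions:

* (i) $Z(y)$ is real.
* (ii) Every slack of $y$ is nonnegative.
* (iii) $Z(y')\ge0$ at every splitting where $\pi'$ is a reflection commuting with $\pi''$.

*Proof.* We use induction on $\ell(\pi)$. The cases $\ell(\pi)\le1$ are clear.

First we reduce to the case where $y$ has slack zero at some proper splitting. This already holds if a splitting as in (iii) exists. Otherwise (iii) is vacuous. Take any $t\le\pi$ and write $\pi=t\sigma=\sigma t'$. Then $t\ne t'$ and $t\not\le\sigma$, so $v_t$ has positive slack at $\sigma\cdot t'$. Subtract from $y$ the largest nonnegative multiple of $v_t$ that preserves (ii). This makes the slack at some proper splitting vanish.

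So suppose the slack vanishes at the proper splitting $\pi'\pi''$. Then $y'$ and $y''$ inherit (i) and (ii) for $\pi'$ and $\pi''$. It remains to check (iii) for them.

Suppose $\pi'$ or $\pi''$ equals $t\sigma=\sigma t$, and let $bv_t$ be the corresponding component. Conditions (i) and (ii), applied to both orders, show that $b$ is real. We can write $\pi=t\tilde\pi$ or $\pi=\tilde\pi t$, and $y=bv_t+\tilde y$, where $\tilde y\in U(\tilde\pi)$ and $Z(\tilde y)$ is real.

If $t$ commutes with $\tilde\pi$, then $b\ge0$ by (iii) for $y$. Otherwise use the opposite splitting $\tilde\pi t'$ or $t'\tilde\pi$, in which $t'\neq t$. There $\tilde y$ has slack zero and $v_t$ has positive slack, so again $b\ge0$. ∎

### Atoms and cells

An *atom* is a vector $v=e^{i\tau}wv_t$ with $\tau\in\mathbb R$. Its *time* $\tau$ is well defined modulo $\eta$, because the convex hull of $Z(Wv)$ is $e^{i\tau}\Pi$. For the same reason, the atoms on the line $\mathbb Cv$ form one circle. Lemma 1 also gives:
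$$\text{for each real representative }\tau\text{ of its time, }Wv\text{ contains exactly one atom }e^{i\tau}v_t.\tag{3}$$

A *cell* is a set of the form
$$A=w\bigcup_{j=1}^r\{e^{i\tau_j}v_t:t\le\pi_j\},\qquad \pi_1\cdots\pi_r\le c,\quad \tau_1\le\dots\le\tau_r\le\tau_1+\eta.$$
It spans the flat $wU(\pi_1\cdots\pi_r)$, and its atoms lie on distinct lines. By (2), the same cell has the presentation
$$\big(w\pi_r^{-1};\ \ c\pi_rc^{-1},\pi_1,\dots,\pi_{r-1};\ \ \tau_r-\eta,\tau_1,\dots,\tau_{r-1}\big).\tag{4}$$
By adding a multiple of $2\pi$ to all times and iterating (4), we can put the times in any prescribed half-open interval of length $\eta$. By (3), the atoms of a cell therefore lie in distinct $W$-orbits.

*Merging* consecutive factors with equal times replaces a cell by one that contains it and has the same span. A cell is *full* if $\pi_1\cdots\pi_r=c$. For a full cell $A$, there is a unique linear form $\xi_A$ equal to $1$ on $A$. It equals $e^{-i\tau_j}Z\circ w^{-1}$ on $wU(\pi_j)$.

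**Lemma 4.** Let $A$ be full, with $\tau_1<\dots<\tau_r<\tau_1+\eta$. Then $\operatorname{Re}\xi_A(v)\le1$ for every atom $v$, with equality only if $v\in A$.

*Proof.* Assume $w=1$. Choose an interval $(a,a+\eta)$ containing all the $\tau_j$ and a representative $\theta$ of the time of $v$. Let $e^{i\theta}v_t\in Wv$ be as in (3). Let $u(\tau)$ be the ordered product of the $\pi_j$ with $\tau_j>\tau$.

By (2), $u(\tau)$ acts on $U(\pi_j)$ as $c$ for $\tau<\tau_j$ and as $1$ for $\tau>\tau_j$. Checking on each $U(\pi_j)$ gives
$$2\sin(\eta/2)\,\xi_A(y)=\int_a^{a+\eta}e^{i(\eta/2-\tau)}Z(u(\tau)y)\,d\tau\qquad(y\in V).$$

By Lemma 1, for $\tau\neq\theta$ the function $\operatorname{Re}(e^{i(\eta/2-\tau)}Z(\cdot))$ has a unique maximizer on $Wv$. This is $e^{i\theta}v_t$ for $\tau>\theta$, and $e^{i\theta}cv_t$ for $\tau<\theta$. The maxima integrate to $\int_{-\eta/2}^{\eta/2}\cos x\,dx=2\sin(\eta/2)$. This proves the inequality.

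If equality holds, then $u(\tau)v$ is the maximizer for almost all $\tau$. Taking $\tau$ near $a+\eta$ gives $v=e^{i\theta}v_t$. The jump at $\theta$ forces $\theta=\tau_j$ and $\pi_jv_t=cv_t$ for some $j$. Thus $t\le\pi_j$. ∎

An *expansion* of $z\in V$ is a finite sum $z=\sum a_vv$ over atoms, with $a_v\ge0$. It is *optimal* if $\sum a_v$ is minimal.

**Theorem 5.**

(a) If $z$ lies in the cone of a cell $A$, its optimal expansions are exactly its expansions supported on $A$.

(b) Every $z\in V$ is a strictly positive combination of the atoms of a unique cell $A(z)$. This cell spans $\langle z\rangle$. It is contained in every cell whose cone contains $z$.

(c) Call the optimal expansion minimizing $\sum a_v^2$ *canonical*. For a one-dimensional flat $L$, let $z_L$ be its term lying on $L$, or $0$ if there is none. Then $z\mapsto z_L$ is continuous. Canonical expansions commute with $W$ and with complex scalars.

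*Proof.* (a) Put the times in a half-open interval of length $\eta$. Append the factor $(\pi_1\cdots\pi_r)^{-1}c$ at time $\tau_r$, and merge equal times. This gives a full cell $A'\supseteq A$. By Lemma 4, the optimal expansions of $z$ are those supported on $A'$.

Consider a merged factor, and cut it between two of its original factors. The corresponding component of $w^{-1}z$, with its phase $e^{i\tau_j}$ removed, has slack zero at this cut. By Lemma 2, every atom used in an expansion on $A'$ lies on one side of each cut. It thus belongs to a single original factor. The appended factor has component $0$, and applying $Z$ shows that none of its atoms is used.

(b) Choose a full cell $A$ maximizing $\operatorname{Re}\xi_A(z)$; this is possible by compactness. Using (4) and merging, assume $\tau_1<\dots<\tau_r<\tau_1+\eta$. Write $z=w\sum e^{i\tau_j}y_j$ with $y_j\in U(\pi_j)$. Maximality gives the hypotheses of Lemma 3 for each $y_j$:

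* Varying $\tau_j$ gives (i).
* Splitting $\pi_j=\pi'\pi''$ and moving $\pi'$ to time $\tau_j-\epsilon$ changes the objective by $\operatorname{Re}((e^{i\epsilon}-1)Z(y_j'))$. This must be nonpositive for small $\epsilon>0$, which gives (ii).
* If $\pi'$ and $\pi''$ commute, both signs of $\epsilon$ are allowed. This gives (iii).

So $z$ lies in the cone of a cell. Choose such a cell with the fewest atoms, and present it with as many nontrivial factors as possible. Then each $y_j$ is nonzero. By Lemma 2 it has positive slack at every proper splitting, since otherwise we could split $\pi_j$ further. In particular no proper splitting has commuting factors, because the slacks for the two orders would sum to zero.

Lemma 3 now gives $y_j-\epsilon\sum_{t\le\pi_j}v_t\in C(\pi_j)$ for small $\epsilon>0$. Hence $z$ has an expansion using every atom of this cell. Uniqueness and the containment statement follow from (a).

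The stabilizer of $z$ permutes $A(z)$. It fixes each atom, because they lie in distinct orbits. So $A(z)\subseteq\langle z\rangle$. The span of $A(z)$ is a flat containing $z$, and therefore equals $\langle z\rangle$.

(c) Equivariance is clear. Let $z^{(k)}\to z$. After passing to a subsequence, the cells $A(z^{(k)})$ have the same $w$ and the same factors, and their times converge. The limit data define a cell whose cone contains $z$, and the components $y_j^{(k)}$ converge in $C(\pi_j)$.

By (a), all the canonical expansions in question are obtained by minimizing $\sum a_t^2$ on the polytopes $\{a\ge0:\sum_{t\le\pi_j}a_tv_t=y\}$. These polytopes vary continuously with $y\in C(\pi_j)$, by Hoffman's error bound for linear inequalities. Hence so do their points of least norm. ∎

## 3. Two maps and their degrees

For an atom $v$ of time $\tau$, put
$$v^*=e^{-imh\tau}\bar v,\qquad v^\sharp=e^{imh\tau}v.$$
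Both are multiples of $v$ by scalars of modulus one. Let $v^\bullet$ denote either $v^*$, in which case put $d=-p$, or $v^\sharp$, in which case put $d=p$. Then $(\lambda wv)^\bullet=\lambda^dwv^\bullet$ for $|\lambda|=1$.

Let $\rho(a)=\max(0,2a^2-a)$ for $a\geq 0$. It vanishes on $[0,\frac12]$, its only positive fixed point is $1$, and $\rho'(1)=3$. Using the canonical expansion $z=\sum a_vv$, define
$$K(z)=\sum\rho(a_v)v^\bullet,\qquad\Phi(z)=z-K(z).$$
These maps are continuous and commute with $W\times\mu_{|d-1|}$. Note that $|d-1|$ is $M$ in the first case and $mh$ in the second.

Fix a subgroup $G\le W\times\mu_{|d-1|}$, and put $E=V^G$. The *index* of an isolated compact set of zeros means the Brouwer degree on a small neighbourhood of it. In dimension zero the index is $1$.

**Lemma 6.**

(a) The map $\Phi:E\to E$ has compact zero set, of total index $d^{\dim E}$.

(b) For all $z$ near a point $z_0$, we have $K(z)\in\langle z_0\rangle$. Consequently, if $X$ is a flat, an isolated compact set of zeros in $E\cap X^\circ$ has the same index in $E$ as in $E\cap X$.

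*Proof.* (a) Put $K_2(z)=\sum a_v^2v^\bullet$. Then $\Phi(z)=-2K_2(z)+O(|z|)$, and $K_2$ is quadratic under positive scaling.

For $z\ne0$ we have $K_2(z)\ne0$. Indeed, take $w=1$ in $A(z)$. The component of $K_2(z)$ in a nonzero $U(\pi_j)$ is a unit multiple of $\sum a_t^2v_t$ or of its conjugate, and $Z(\sum a_t^2v_t)>0$.

So the total index is the degree of $K_2/|K_2|$ on the unit sphere of $E\cong\mathbb C^k$. This map satisfies $f(\lambda z)=\lambda^df(z)$ for $|\lambda|=1$. Such maps are sections of an $S^{2k-1}$-bundle over $\mathbb{CP}^{k-1}$. The base has dimension $2k-2$, so all sections are homotopic. One of them is $(r_je^{i\theta_j})_j\mapsto(r_je^{id\theta_j})_j$, which has degree $d^k$.

(b) If $L\not\subseteq\langle z_0\rangle$, then $(z_0)_L=0$. Nearby, the coefficient on $L$ is below $\frac12$ and contributes nothing to $K$. The last assertion is the reduction property of degree: if $K$ takes values in a subspace, the index of $\mathrm{id}-K$ can be computed in that subspace. ∎

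## 4. Proof of Theorem A(1) and A(3)

We use Tzanaki's description of $\Gamma$ [T], in the block form of [J, §§2–4]. The vertices are the pairs $(t,k)$ with $0\le k\le mh+1$ and $t\in T_k$. For a set $f$ of vertices, let $f_{(k)}$ be the product of its reflections with index $k$; these commute.

The set $f$ is a face if and only if $\pi_f=f_{(mh+1)}\cdots f_{(0)}$ lies below $c$ and has length $|f|$. Its type is the orbit of $U(\pi_f)$. The rotation is
$$\mathcal R(t,k)=\begin{cases}(t,k-h)&\text{if }k\ge h,\\(ctc^{-1},k-h+M)&\text{if }k<h.\end{cases}$$
The faces of $\mathrm{CPF}$ are the pairs $(f,wW_f)$, where $W_f$ is the pointwise stabilizer of $U(\pi_f)$.

Let $\Sigma$ be the complex whose faces are the subsets of cells that consist of atoms with $v^*=v$. The group $W\times\mu_M$ acts on $\Sigma$. Put $\alpha(t,k)=e^{i(1-k)\eta/M}v_t$.

**Lemma 7.** The map $(f,wW_f)\mapsto w\,\alpha(f)$ is a $W$-equivariant isomorphism $\mathrm{CPF}\to\Sigma$. Multiplication by $\zeta$ is a lift $\mathbf R$ of $\mathcal R$. Each face of $\Sigma$ is a linearly independent cell, and it remains a cell when its atoms are multiplied by phases close to $1$.

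*Proof.* For $t\in T_k$, Lemma 1 shows that $e^{i\tau}v_t$ is $*$-fixed exactly when $M\tau\equiv(1-k)\eta\pmod{h\eta}$. So the $\alpha(t,k)$ are precisely the $*$-fixed atoms of this form with $\tau\in(\eta/M-\eta,\eta/M]$.

Given a face of $\Sigma$, present a cell containing it with distinct times in this interval. The face is then $w\alpha(f)$ for some set $f$ of vertices. Each $f_{(k)}$ lies below $c$, and hence below the factor with the corresponding time. So $f\in\Gamma$.

Conversely, if $f\in\Gamma$, then $\alpha(f)$ is a cell whose factors are single reflections. Factors with equal times commute, so the times can be perturbed independently. The stabilizer of $\alpha(f)$ is $W_f$. By (3), distinct faces $f$ give distinct orbits.

Finally, $\zeta\alpha(t,k)=\alpha(t,k-h)$ for $k\ge h$, and $c\zeta\alpha(t,k)=\alpha(ctc^{-1},k-h+M)$ for $k<h$. ∎

*Comparison with [J].* Complex conjugation preserves atoms and optimal expansions, and reverses times. It therefore acts on $\Sigma$. The involution $\mathbf S(z)=\zeta^{-m}\bar z$ inverts $\mathbf R$. It fixes $\alpha(s,0)$ for $s\in S_-$, and sends $\alpha(s,1)$ to $\alpha(s,mh+1)$ for $s\in S_+$. These vertices meet every $\mathcal R$-orbit, so $\mathbf S$ lifts the reflection $\mathcal S$ of [J]. By [J, Theorem 1.2], such a pair of lifts is unique up to the centre of $W$.

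**Proposition 8.** For every subgroup $G\le W\times\mu_M$,
$$\sum_{F\in\Sigma,\ GF=F}(-1)^{|F/G|}=(-p)^{\dim V^G},$$
where the empty face is included.

*Proof.* Take $v^\bullet=v^*$, and suppose $\Phi(z)=0$. Atoms of $A(z)$ with different times span independent subspaces. So for each time $\tau$,
$$\sum a_vv=\sum\rho(a_v)v^*,$$
where both sums run over the atoms of that time. Apply the involution $y\mapsto e^{-imh\tau}\bar y$ and subtract. This gives
$$\sum(a_v+\rho(a_v))(v-v^*)=0.$$
Write $v^*=\kappa_vv$ with $|\kappa_v|=1$, and apply a linear form equal to $1$ on $A(z)$. We get $\sum(a_v+\rho(a_v))(1-\kappa_v)=0$. Taking real parts gives $\kappa_v=1$ whenever $a_v>0$.

The support is therefore a face $F$ of $\Sigma$. Linear independence gives $a_v=\rho(a_v)$, so $a_v=1$ on $F$. Conversely, each $z_F=\sum_{v\in F}v$ is a zero, and $A(z_F)=F$. Hence the zeros in $E$ correspond to the $G$-stable faces.

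Let $F$ be $G$-stable, with span $X=\langle z_F\rangle$. The sums over the $G$-orbits in $F$ form a basis of $E\cap X$. By Lemma 7 and Theorem 5(a), near $z_F$ the map $\Phi$ acts on each coordinate in this basis by
$$re^{i\theta}\longmapsto re^{i\theta}-\rho(r)e^{-ip\theta}.$$
Its real derivative at $1$ is $\operatorname{diag}(-2,1+p)$, which has negative determinant. By Lemma 6(b), the index of $z_F$ is $(-1)^{|F/G|}$. Now apply Lemma 6(a). ∎

**Proof of A(3).** Let $g=\lambda w$. In the Hopf trace formula for reduced homology, a $g$-stable face on which $g$ has $o$ cycles contributes $(-1)^{o-1}$. Proposition 8 gives $(-1)^{n-1}\operatorname{tr}(g)=-(-p)^k$. ∎

**Proof of A(1).** For $Y\in\mathcal L_\lambda$, let $\nu(Y)$ be the number of faces $F\in\Sigma$ with $z_F\in Y^\circ$.

Write $Y=X'\cap\ker(w-\lambda)$. Then $Y=V^G$, where $G$ is generated by $\lambda^{-1}w$ and the pointwise stabilizer of $X'$. If $z_F\in Y$, then $Y'=Y\cap\langle z_F\rangle$ is the unique intersection of $Y$ with a flat such that $z_F\in Y'^\circ$. Its dimension is $|F/G|$. So Proposition 8 reads
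$$\sum_{Y'}(-1)^{\dim Y'}\nu(Y')=(-p)^{\dim Y}.$$
Every $Y'$ again belongs to $\mathcal L_\lambda$. Comparing with (1) and using induction on $\dim Y$, we obtain
$$\nu(Y)=(-1)^{\dim Y}\chi_Y(-p).\tag{5}$$

The face of $\Gamma$ represented by $F$ is fixed by $\mathcal R^j$ exactly when $wz_F=\lambda z_F$ for some $w\in W$. The restriction of such a $w$ to $\langle z_F\rangle$ is unique. Hence there is then exactly one $Y\in\mathcal L_\lambda$ with $z_F\in Y^\circ$, namely $Y=\langle z_F\rangle\cap\ker(w-\lambda)$. The type of the face is $\langle Y\rangle$. Since $N_Y$ acts freely on $Y^\circ$, the orbit of $Y$ accounts for $\nu(Y)/|N_Y|$ faces of $\Gamma$. ∎

*Example.* Take $W=\mathfrak S_4$, $m=1$, $\lambda=-1$ and $X=V$. The only orbit is that of $Y=\{(a,-a,b,-b)\}$, with $\chi_Y(x)=(x-1)(x-3)$ and $|N_Y|=8$. The formula gives $6\cdot8/8=6$, the number of centrally symmetric triangulations of a hexagon.

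## 5. Proof of Theorem A(2)

**Polynomiality.** Choose an hsop $\Theta$. Using the invariant bilinear form, consider the ideal $I=\{(\delta,\Theta):\delta\in D\}$ of $\mathbb C[X]$. This is a variant of the Solomon–Terao ideal of [AMMN].

At a point $x\ne0$, the values $\delta(x)$ span $\langle x\rangle$. By equivariance, $\Theta(x)$ is a nonzero vector of $\langle x\rangle$. The form is nondegenerate on every flat, so $I$ vanishes only at the origin.

An $N_X$-stable graded lift of $B$ to $D$ therefore gives a regular sequence generating $I$. By the Koszul resolution, $\gamma_X$ is the Hilbert series of $(\mathbb C[X]/I)^{N_X}$. Thus $\gamma_X\in\mathbb N[q]$.

**Evaluation.** Fix $w\in N_X$, and put $g=\lambda^{-1}w$ and $Y=X^g$. The element $g$ acts on $X^*$ as $\lambda w$, and on $B_b$ as $\lambda^{b-1}w=\lambda^{p+b}w$. Choose a homogeneous basis $\delta_i$ of $D$ consisting of $g$-eigenvectors, with eigenvalues $\epsilon_i$. At $q=\lambda s$, the term of $w$ in $\gamma_X$ is
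$$\frac{\prod_i(1-\epsilon_is^{p+b_i})}{\det(1-sg\mid X^*)}.\tag{6}$$
We compute its limit as $s\to1$.

For every $y\in Y$, the $\epsilon_i$ are the eigenvalues of $g$ on the fibre $D/\mathfrak m_yD$. Near $y$, the arrangement is the product of $\langle y\rangle$ with an essential arrangement in the orthogonal complement of $\langle y\rangle$ in $X$. So the localization of $D$ at $y$ contains the constant fields along $\langle y\rangle$ and the $g$-invariant Euler field $\mathcal E_y$ of that complement. If $\langle y\rangle\ne X$, these fields are independent in the fibre.

*Case 1: $\langle Y\rangle\ne X$.* Take $y\in Y^\circ$. The constant fields along $Y$, together with $\mathcal E_y$, show that at least $\dim Y+1$ of the $\epsilon_i$ equal $1$. So (6) tends to $0$.

*Case 2: $\langle Y\rangle=X$.* At $y\in Y^\circ$ the fibre is $X$, so the $\epsilon_i$ are the eigenvalues of $g$ on $X$. The $\dim Y$ invariant fields $\delta_i$ restrict to fields on $Y$ tangent to its arrangement. They are independent at every point of $Y^\circ$.

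Now let $y$ be a generic point of a hyperplane $Y'$ of the arrangement in $Y$. In an invariant germ $\sum f_i\delta_i$ at $y$, each $f_i$ with $\epsilon_i\ne1$ vanishes on $Y$. So the restricted invariant fields locally generate the constant fields along $Y'$ and the field $\mathcal E_y|_Y$. The latter is a linear projection with kernel $Y'$. Hence the determinant of the restricted fields vanishes to order exactly one along $Y'$.

By Saito's criterion, these fields form a basis of the module of tangent fields on $Y$. Terao's factorization theorem gives $\chi_Y(x)=\prod_{\epsilon_i=1}(x-b_i)$. Both theorems are in [OT2, Chapter 4]. By (5),
$$\nu(Y)=\prod_{\epsilon_i=1}(p+b_i)>0.$$
So some face $F$ has $z_F\in Y^\circ$, and $g$ permutes the basis $F$ of $X$. Thus $g$ has the same eigenvalues on $X$ and on $X^*$. The factors of (6) with $\epsilon_i\ne1$ cancel in the limit, and (6) tends to $\nu(Y)$.

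The elements $w$ in Case 2 correspond bijectively to the $Y\in\mathcal L_\lambda$ with $\langle Y\rangle=X$. The $N_X$-orbit of such a $Y$ has $|N_X|/|N_Y|$ elements. Hence $\gamma_X(\lambda)$ is the sum in A(1).

Finally, apply Case 1 with $\lambda=1$ to a reflection $w\in N_X$. It shows that $w$ acts trivially on $B$. If reflections generate $N_X$, Molien's formula then gives the stated product. ∎

## 6. Proof of Theorem B

An element $[w;\pi_1,\dots,\pi_m]$ of $\mathrm{Park}$ consists of a factorization $c=\pi_0\pi_1\cdots\pi_m$ and a coset $wW_{\pi_0}$. Here $W_{\pi_0}$ is the pointwise stabilizer of $\ker(\pi_0-1)$. The partial products form the multichain used in [R1]. The group $W$ acts on the coset, and $e^{2\pi i/mh}$ acts by
$$[w;\pi_1,\dots,\pi_m]\longmapsto[wc\pi_m^{-1}c^{-1};\ c\pi_mc^{-1},\pi_1,\dots,\pi_{m-1}].$$

Put $\tau_j=(j-1)\eta/m$. To this element associate the *parking cell*
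$$P=wc\bigcup_{j=1}^m\{e^{i\tau_j}v_t:t\le\pi_j\}.$$
Since $cU(\pi_1\cdots\pi_m)=\ker(\pi_0-1)$, statement (3) shows that this is a bijection from $\mathrm{Park}$ to the set of parking cells. By (4), it is $W\times\mu_{mh}$-equivariant.

Let $X_P$ be the span of $P$, and put $C_P=\operatorname{cone}(P)\cap X_P^\circ$. Call the elements of $(\eta/m)\mathbb Z$ *grid times*.

**Lemma 9.**

(a) The sets $C_P$ are disjoint. Their union contains every $z$ for which $A(z)$ has only grid times.

(b) Let $z_0\in C_P$ and $\epsilon>0$. Every $z\in X_P$ close enough to $z_0$ lies in the cone of a cell obtained from $P$ by factoring each $\pi_j$ and giving its factors times within $\epsilon$ of $\tau_j$.

*Proof.* (a) If $A(z)$ has only grid times, merging equal times gives a parking cell $P$ with $z\in C_P$.

Conversely, suppose $z\in C_P$. Then $A(z)\subseteq P$, and both span $X_P$. By (3), the vector $(wc)^{-1}v$ is determined by $v$ for each $v\in A(z)$. These vectors determine the subspaces $U(\pi_j)$ and the restriction of $(wc)^{-1}$ to $X_P$. Hence they determine $P$.

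(b) Let $z^{(k)}\to z_0$ in $X_P$. Eventually $z^{(k)}\in X_P^\circ$. Present the cells $A(z^{(k)})$ with nontrivial factors and with times in $[-\eta/2m,\eta-\eta/2m)$. Pass to a subsequence with constant discrete data and convergent times.

The limit cell spans $X_P$ and contains $A(z_0)$, which also spans $X_P$. So each of its factors contributes an atom of $A(z_0)$, and all limit times are grid times. By (a), merging them gives $P$. The assertion therefore holds along a subsequence of every such sequence, which suffices. ∎

Now take $v^\bullet=v^\sharp$, a subgroup $G\le W\times\mu_{mh}$, and $E=V^G$.

Suppose $\Phi(z)=0$. For each time $\tau$ of $A(z)$, take the corresponding component and apply a form equal to $1$ on $A(z)$. This gives $0<\sum a_v=e^{imh\tau}\sum\rho(a_v)$. So $\tau$ is a grid time, and $z$ lies in a unique $C_P$.

By Lemmas 6(b) and 9(b), all nearby zeros lie in the same $C_P$. Thus the zeros in each $C_P\cap E$ form an isolated compact set. This set is empty unless $P$ is $G$-stable.

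**Lemma 10.** If $P$ is $G$-stable, the set of zeros in $C_P\cap E$ has index $1$.

*Proof.* By Lemma 6(b), we may work in $E'=E\cap X_P$. Conjugating $G$, we may assume $wc=1$. Put $e_P=\sum_{v\in P}v\in C_P\cap E$, and define
$$\Phi_s(z)=(1-s)\Phi(z)+s(e_P-z),\qquad 0\le s\le1.$$
Let $\Omega\subseteq E'\cap X_P^\circ$ be an open neighbourhood of $C_P\cap E$ on which Lemma 9(b) holds for a small $\epsilon$.

*Step 1: all zeros of $\Phi_s$ in $\Omega$ lie in $C_P$.* This is known for $s=0$, so let $s>0$. Given $z\in\Omega$, write $\pi_j=\sigma_1\cdots\sigma_l$ as in Lemma 9(b), with nontrivial factors and times $\theta_1<\dots<\theta_l$.

Suppose $\theta_1<\tau_j$. Project to $U(\sigma_1)$ along the other summands, and apply $\operatorname{Im}(e^{-i\theta_1}Z)$. The vector $z$ gives $0$. The vector $-K(z)$ gives $-\sin(mh\theta_1)\sum\rho(a_v)\ge0$. The vector $e_P$ gives
$$\operatorname{Im}\big(e^{i(\tau_j-\theta_1)}\beta\big),\qquad \beta=\sum_{t\le\pi_j}Z(v_t'),$$
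where primes refer to the splitting $\sigma_1\cdot(\sigma_2\cdots\sigma_l)$.

By Lemma 2, either $\operatorname{Im}\beta>0$ or $\beta$ is a positive integer. Only finitely many $\beta$ occur, so the contribution of $e_P$ is positive when $\epsilon$ is small. Hence $\Phi_s(z)\ne0$.

If $\theta_l>\tau_j$, project to $U(\sigma_l)$ instead; all the signs are reversed. So a zero has only grid times, and lies in $C_P$.

*Step 2: the zeros $(z,s)$ with $z\in C_P\cap E$ form a compact set.* A form equal to $1$ on $P$ sends $\Phi_s(z)$ to
$$(1-s)\sum(a_v-\rho(a_v))+s\Big(|P|-\sum a_v\Big).$$
This is negative for large $z$, so the set is bounded.

Suppose that zeros $(z_k,s_k)$ converge to $(z,s)$ with $X'=\langle z\rangle\ne X_P$. For large $k$, Lemma 6(b) gives $K(z_k)\in X'$, and so
$$(1-2s_k)z_k+s_ke_P\in X'.$$
Since $e_P\notin X'$, passing to the limit gives $s=0$. Then for large $k$, the displayed vector has an expansion on $P$ that uses all of $A(z_k)$. By Theorem 5 it lies in $X_P^\circ$, a contradiction.

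By homotopy invariance, the index equals that of $z\mapsto e_P-z$ on the complex vector space $E'$, which is $1$. ∎

Lemmas 6(a) and 10 give $|\mathrm{Park}^G|=p^{\dim V^G}$. For cyclic $G$ this is the Weak Conjecture.

Now let $\Theta$ be an hsop with $V^\Theta$ reduced. It commutes with $G$, so it preserves $E$. On $E$, the system $\Theta(x)=x$ has no solutions at infinity. Its solutions are simple, because $d\Theta_x-1$ is invertible and preserves $E$. By Bézout's theorem there are $p^{\dim E}$ of them.

So every subgroup has the same number of fixed points on $\mathrm{Park}$ and on $V^\Theta$. By Burnside's theorem on marks, the two $W\times\mu_{mh}$-sets are isomorphic. ∎

## 7. Proof of Theorem C

In this section $W=\mathfrak S_n$ with $n\ge3$, so the rank is $n-1$, and $m=1$. A face of $\mathrm{CPF}$ is a dissection of a regular $(n+2)$-gon together with a distribution of the labels $1,\dots,n$, in which each $(k+2)$-gon receives $k$ labels [DJ2, J]. By uniqueness of lifts, the dihedral action is the geometric one.

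Let $\Lambda$ be the character of the top homology, and $\Delta$ that of the diagonal coinvariants. At a dihedral element with eigenvalues $q,t$ on the plane, $\Delta$ is the bigraded character evaluated at $(q,t)$. Let $\varepsilon$ be the determinant on the plane times the sign of the permutation of the polygon's vertices. We prove that $\Delta=\varepsilon\Lambda$.

We use two specializations of the bigraded character, due to Garsia and Haiman [GH] and Haiman [H].

* At $t=q^{-1}$, its value at $w$ is $\operatorname{sgn}(w)\,q^{-\binom n2}\det(1-q^{n+1}w)/\det(1-qw)$, with determinants taken on $V$.
* At $t=1$, its Frobenius characteristic $Q_n$ is the sum over Dyck paths of $q^{\mathrm{area}}\prod e_k$, with one factor $e_k$ for each vertical run of length $k$.

Decomposing a Dyck path after its first run shows that $Q(z)=\sum_{n\ge0} Q_nz^n$ is the unique solution of
$$Q(z)=\sum_{k\ge0}q^{\binom k2}e_kz^k\prod_{a=0}^{k-1}Q(q^az).\tag{7}$$

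**Rotations.** Let $q\to\lambda=\zeta^j$, and put $k=\dim\ker(\lambda w-1)$. Pair each eigenvalue of $w$ in the denominator with its inverse in the numerator. The determinant quotient tends to $(-1)^{n-1-k}(n+1)^k\det(\lambda w)^{-1}$. By Theorem A(3),
$$\Delta=\lambda^{-(n-1)(n+2)/2}\Lambda=(-1)^{j(n-1)}\Lambda=\varepsilon\Lambda.$$

**Reflections.** Let $\sigma$ be a reflection of the polygon. By the Hopf trace formula, the Frobenius characteristic $L_n$ of $(-1)^{n-1}\Lambda(\sigma,\cdot)$ is a weighted sum over $\sigma$-symmetric dissections. Each orbit of diagonals has weight $-1$. Each fixed $(k+2)$-gon has weight $h_k$. Each exchanged pair of $(k+2)$-gons has the plethysm $p_2[h_k]$ as its weight.

Let $u$ mark labels, and put $H(x)=\sum_{k\ge0} h_kx^k$. Let $b$ be the generating function for what can be attached to a mirror pair of sides. Then
$$b=1-\sum_{k\ge1}p_2[h_k]u^{2k}b^{k+1}.$$
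Put $x=u\sqrt b$, and let $H_0,H_1$ be the even and odd parts of $H(x)$. The equation for $b$ becomes
$$bH(x)H(-x)=b(H_0^2-H_1^2)=1.$$

A fixed region meets the axis in two sides, in a side and a vertex, or in two vertices. With its attachments, its generating function is respectively $H_0-1$, $\sqrt b\,H_1$, or $b(H_0-1)$. Chaining regions along the axis gives the series $\sum L_nu^n$ for the three kinds of axis:
$$L^{ss}=1-\frac1{H_0},\qquad L^{sv}=\frac{\sqrt b\,H_1}{H_0},$$
$$L^{vv}=b(H_0-1)-\frac{bH_1^2}{H_0}+(b-1)=\frac1{H_0}-1.$$
The term $b-1$ counts the dissections that contain the axis as a diagonal.

Set $q=-1$ and $z=-iu$. We claim that $Q$ equals
$$\tilde Q=\frac{1-i\sqrt b\,H_1}{H_0}.$$
We have $\tilde Q(z)\tilde Q(-z)=b$ and $\sum e_kx^k=1/H(-x)=bH(x)$. So the right side of (7), evaluated at $\tilde Q$, is $bH_0-i\sqrt b\,H_1\tilde Q=\tilde Q$. This proves the claim.

Comparing coefficients, the Frobenius characteristic of $\Lambda(\sigma,\cdot)$ is $Q_n$ multiplied by $(-1)^{n/2}$, $(-1)^{(n-1)/2}$ or $(-1)^{n/2-1}$, for axes of kind $ss$, $sv$ or $vv$ respectively. In each case this sign is $\varepsilon(\sigma)$. ∎
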